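\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\vau}{\mathbf v}
\newcommand{\de}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\oc}{\mathsf c}
\newcommand{\os}{\mathsf s}
\newcommand{\ov}{\mathsf v}
\newcommand{\so}{\mathfrak{so}}

\begin{document}
\title{Symmetric Collision Laws Have a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ identical particles whose velocities are transformed, at random times, by a random orthogonal matrix. We assume only that the law of this matrix is invariant under relabeling particles and reversing velocities. For $N$ divisible by a certain power of two, we show that either the collisions generate a finite group or the evolution has a spectral gap. In particular, every infinite subgroup of $O(N)$ that contains the signed permutation matrices has a spectral gap, with no algebraic or Diophantine assumption on its other elements. We also obtain Kac's conjecture for every ergodic symmetric linear $k$-body collision law, and for three dimensional collisions with any irreducible distribution of impact directions.
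\end{abstract}

\maketitle

\section{Introduction}

Mark Kac \cite{Kac} proposed to study the approach to equilibrium of a gas through a random walk on its energy sphere. The state is a vector $\vau\in\R^N$ of one dimensional velocities. At each step two of its coordinates are chosen at random and rotated by an angle with law $\nu$. Kac conjectured that, when every particle collides at a rate of order one, the distribution of $\vau$ converges in $L^2$ at a rate that does not depend on $N$.

For uniform $\nu$ this was proved by Janvresse \cite{Jan}, and the gap was computed in \cite{CCL,Mas}. Three dimensional collisions that conserve momentum are treated in \cite{CCL,CGL}. The methods of \cite{CCL,CGL,Cap} reduce the problem to the gap for a small number of particles. That gap comes from the continuous randomness in a single collision.

Bonetto, Han and Loss \cite{BHL} studied a small Kac system in contact with a large reservoir. Using the information in place of the entropy, they removed the regularity assumption on $\nu$ made in \cite{BGLR}. They showed that the entropy of the system falls exponentially fast to a small fraction of its initial value. For such general $\nu$ they leave aside the uniqueness of the equilibrium, and they raise the possibility that the rest of the relaxation is slow. This leads to a basic question. Does exponential approach to equilibrium require anything of the collision law besides ergodicity?

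We study this question in $L^2$, for all collisions that are linear and conserve the energy. A \emph{collision law} is a Borel probability measure $\mu$ on $O(N)$. Any number of particles may take part in a collision. The master equation on $\Sp^{N-1}(\sqrt N)$, with its normalized uniform measure, is
\begin{equation}\label{master}
\frac{\partial F}{\partial t}(\vau)=\int\big[F(g^{-1}\vau)-F(\vau)\big]\,\mu(\de g)\ .
\end{equation}
For a vector $f$ in any continuous unitary representation of $O(N)$ we set
\[
D_f(g)=\|gf-f\|\ ,\qquad \cE_\mu(f)=\int D_f(g)^2\,\mu(\de g)\ .
\]
We write $P$ for the projection onto the vectors fixed by $SO(N)$. A probability density that solves \eqref{master} satisfies $\frac{\de}{\de t}\|F-1\|_2^2=-\cE_\mu(F)$.

Let $W_N$ be the group of signed permutation matrices. We call $\mu$ \emph{symmetric} if it is invariant under conjugation by $W_N$. This says that the particles are identical and that none of them has a preferred direction of motion. Kac's law with even $\nu$ is symmetric.

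For finitely supported $\mu$ our question is a well known problem about compact groups. A subgroup $\Gamma\subset O(N)$ has a \emph{spectral gap} if there are a finite set $S\subset\Gamma$ and $c>0$ such that
\[
\sum_{g\in S}D_f(g)^2\ge c\,\|f-Pf\|^2
\]
in every representation. The spectral gap conjecture predicts this for every dense subgroup. Its weaker form for almost every tuple in $SU(2)$, due to Gamburd, Jakobson and Sarnak \cite{GJS}, is open as well; zero--one laws are proved in \cite{Fis,PS}. Bourgain and Gamburd \cite{BG1,BG2} proved the gap in $SU(d)$ for generators with algebraic entries. Benoist and de Saxc\'e \cite{BdS} extended this to all compact simple Lie groups and showed that the gap is equivalent to a weak Diophantine property. For general generators, Varj\'u \cite{Var} gave a lower bound that decays like a power of the logarithm of the highest weight.

Our first result shows that symmetry can replace all arithmetic assumptions.

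\begin{theorem}\label{main}
There is a power of two $q$ with the following property. Let $N$ be a multiple of $q$, and let $\mu$ be a symmetric collision law on $O(N)$ whose support generates an infinite group. Then there is $c>0$ such that
\[
\cE_\mu(f)\ge c\,\|f-Pf\|^2
\]
in every unitary representation of $O(N)$. In particular, solutions of \eqref{master} satisfy $\|F_t-1\|_2^2\le e^{-ct}\|F_0-1\|_2^2$. One can use the same $c$ for all symmetric laws in a weak neighborhood of $\mu$.
\end{theorem}

If the group is finite, \eqref{master} is not ergodic. Thus for these laws ergodicity and exponential relaxation are equivalent. In terms of groups we have

\begin{corollary}\label{groups}
Let $N$ be a multiple of $q$. Every infinite subgroup of $O(N)$ that contains $W_N$, or is normalized by it, has a spectral gap. More precisely, let $g\in O(N)$ be any matrix with
\begin{equation}\label{good}
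\sum_{i\le N/2}g_{i1}^2\ \notin\ \Big\{0,\ \frac{2-\sqrt2}{4},\ \frac12,\ \frac{2+\sqrt2}4,\ 1\Big\}\ .
\end{equation}
Then, with $C(g)$ locally bounded on the open set \eqref{good},
\begin{equation}\label{oneg}
\|f-Pf\|\le C(g)\max_{\sigma\in W_N}D_f(\sigma g\sigma^{-1})\ .
\end{equation}
\end{corollary}

So one finite subgroup forces a spectral gap on every infinite group that contains it. The entries of $g$ may be algebraically independent or of Liouville type, and $g$ may mix all $N$ coordinates.

Next we let $N$ grow while the collision law stays fixed. No divisibility condition is needed here. For velocities in $\R^3$ and $\omega\in\Sp^2$, let $T^\omega_{ij}$ be the elastic collision
\[
v_i\mapsto v_i-\big((v_i-v_j)\cdot\omega\big)\omega\ ,\qquad
v_j\mapsto v_j+\big((v_i-v_j)\cdot\omega\big)\omega\ .
\]

\begin{theorem}\label{uniform}
Consider either of the following models.
\begin{itemize}
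\item[(a)] The state space is $\Sp^{N-1}(\sqrt N)$. The law $\mu_N$ applies a fixed symmetric collision law on $O(k)$ to $k$ distinct particles chosen uniformly. For some $N$ the support of $\mu_N$ generates an infinite group.
\item[(b)] The state space is $\{\vau\in(\R^3)^N:\sum v_i=0,\ \sum|v_i|^2=N\}$. The law $\mu_N$ is that of $T^\omega_{ij}$, where the pair is uniform and $\omega$ is independent of it with a fixed law $\beta$. The support of $\beta$ is not contained in the union of a plane through the origin and its normal line.
\end{itemize}
Then there are $c>0$ and $N_1$ such that for all $N\ge N_1$ and all $F\in L^2$,
\[
N\cE_{\mu_N}(F)\ge c\,\Big\|F-\int F\Big\|_2^2\ .
\]
\end{theorem}

In both cases the last assumption is necessary for ergodicity.

\begin{remark}
The model of \cite{BHL} has three collision rates: within the system, within the reservoir, and between the two. If all three are positive, its Dirichlet form dominates a fixed multiple of the form in (a), with $N$ the total number of particles. Since $D_f(g)=D_f(g^{-1})$, the law $\nu$ need not be even. Hence, if $\nu$ is not concentrated on $\frac\pi2\Z$ and $N$ is large, the entropy at time $t$ is at most $e^{-ct}\|F_0-1\|_2^2$, with $c$ independent of the two particle numbers. This does not bound the entropy by its own initial value.
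\end{remark}

These results have clear limits. The number $q$ comes from a compactness argument and we do not estimate it. The divisibility of $N$ is used to construct Hurwitz--Radon matrices, and we do not know how to avoid it in Theorem \ref{main}. The symmetry is essential to the proof, and the general spectral gap conjecture remains open.

The idea of the proof is the following. In the group generated by the collisions we find $2n$ collective velocities that behave like a system and a reservoir of $n$ particles each, colliding through one fixed angle. A suitable sequence of these collisions is again such a model, with a much smaller angle. We show that it moves an almost invariant vector \emph{less} than a single collision does. We can therefore descend to arbitrarily small angles without losing almost invariance. At the wavelength of the representation this is impossible.

Several ingredients are borrowed. Splitting the square of a Laplacian into equal, adjacent and disjoint pairs is used in \cite{Cap,KKN}. Ozawa \cite{Oza} proved an inequality in the spirit of our Lemma \ref{key} for groups of elementary matrices without property (T). The passage from almost invariant vectors to cocycles, and the use of commuting subgroups, follow \cite{Sha}. The sequence of collisions is built from Thom's almost laws \cite{Thom}.

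Section 2 proves Theorem \ref{main} and Corollary \ref{groups} from an estimate for the system and reservoir. Section 3 proves that estimate, and Section 4 proves Theorem \ref{uniform}. The computation behind Lemma \ref{key} is in the appendix.

\section{Proof of Theorem \ref{main}}

We use repeatedly that $D_f(gh)\le D_f(g)+D_f(h)$. For orthonormal vectors $y,y'$ let $E(y,y')=y'y^T-yy'^T$. Thus $e^{\theta E(y,y')}$ rotates $y$ toward $y'$ by the angle $\theta$. Set
\[
E_{ij}=E(e_i,e_j)\ ,\qquad r_{ij}(\theta)=e^{\theta E_{ij}}\ .
\]
Let $s_u$ be the reflection with unit normal $u$, and write $s_i=s_{e_i}$.

Split $2n$ particles into a system $A$ and a reservoir $B$ with $n$ particles each. In a unitary representation of $O(2n)$ define
\[
\Delta_\theta=\frac1{n^2}\sum_{i\in A,\,j\in B}\big(2-r_{ij}(\theta)-r_{ij}(\theta)^{-1}\big)\ .
\]
Then $\langle f,\Delta_\theta f\rangle$ is the average of $D_f(r_{ij}(\theta))^2$. The following lemma is proved in Section 3.

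\begin{lemma}\label{core}
There is an even $n$ such that, for every $\theta\notin\frac\pi2\Z$,
\[
\langle f,\Delta_\theta f\rangle\ge c(\theta)\,\|f-Pf\|^2
\]
in every unitary representation of $O(2n)$. The constant $c(\theta)$ is locally bounded away from zero on $\R\setminus\frac\pi2\Z$.
\end{lemma}

We fix this $n$ and put $q=2^n$. We also need a standard fact.

\begin{lemma}\label{span}
Let $V$ be a Euclidean space and let $E_1,\dots,E_m$ span $\so(V)$. In every unitary representation of $O(V)$,
\[
\|f-Pf\|\le C\max_i\sup_t D_f(e^{tE_i})\ .
\]
The constant can be kept fixed under small perturbations of the $E_i$.
\end{lemma}

\begin{proof}
By the inverse function theorem, the products $e^{t_1E_1}\cdots e^{t_mE_m}$ cover a ball around the identity. Its radius can be kept fixed under small perturbations. Every element of $SO(V)$ is a product of a bounded number of elements of this ball. Finally, $\|f-Pf\|\le\sup_{g\in SO(V)}D_f(g)$.
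\end{proof}

The group $W_N$ acts irreducibly on $\so(N)$. Indeed, the $E_{ij}$ with $i<j$ are eigenvectors of the sign changes with distinct characters, and they are permuted transitively up to sign.

Write $\R^N=U\oplus U'$, where $U$ is spanned by the first $N/2$ coordinate vectors. Since $N/2$ is a multiple of $2^{n-1}$, there are signed permutation matrices $J_1=I,J_2,\dots,J_n$ of size $N/2$ such that
\begin{equation}\label{HR}
J_1y,\dots,J_ny\ \text{ are orthonormal for every unit vector } y\ .
\end{equation}
This is the Hurwitz--Radon construction. For $1\le a<n$ take
\[
J_{a+1}=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(a-1)}\otimes\begin{pmatrix}0&-1\\1&0\end{pmatrix}\otimes I\ .
\]
These matrices are skew and anticommute. Hence $J_a^TJ_b$ is skew for $a\ne b$, which gives \eqref{HR}.

We first prove \eqref{oneg}. Write
\[
u=ge_1=\cos\alpha\ y+\sin\alpha\ y'\ ,
\]
with unit vectors $y\in U$, $y'\in U'$ and $\alpha\in[0,\pi/2]$. Condition \eqref{good} says that $4\alpha\notin\frac\pi2\Z$. Let $\rho=I\oplus(-I)\in W_N$. The angle from $\rho u$ to $u$ is $2\alpha$, and so
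\[
e^{4\alpha E(y,y')}=s_us_{\rho u}=g\,(s_1g^{-1}s_1)\,(s_1\rho\, g\,\rho s_1)\,(\rho g^{-1}\rho)\ .
\]
Let $\delta=\max_{\sigma}D_f(\sigma g\sigma^{-1})$. Conjugating this identity by $\sigma(J_a\oplus J_b)$, with $\sigma\in W_N$, gives
\[
D_f\big(e^{4\alpha E(\sigma J_ay,\,\sigma J_by')}\big)\le4\delta\ ,\qquad 1\le a,b\le n\ .
\]
By \eqref{HR} the $2n$ vectors $\sigma J_ay$ and $\sigma J_by'$ are orthonormal. We apply Lemma \ref{core} to the orthogonal group of their span. It shows that $f$ is within $4\delta\,c(4\alpha)^{-1/2}$ of a vector fixed by all rotations of that span. Therefore
\[
D_f\big(e^{t\sigma E(y,y')\sigma^{-1}}\big)\le8\delta\,c(4\alpha)^{-1/2}\qquad\text{for all }t\in\R,\ \sigma\in W_N\ .
\]
By irreducibility the matrices $\sigma E(y,y')\sigma^{-1}$ span $\so(N)$, so Lemma \ref{span} gives \eqref{oneg}. The constant is locally bounded because $\alpha$, $y$ and $y'$ depend continuously on $g$.

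Now let $\Gamma$ be infinite and normalized by $W_N$. The Lie algebra of its closure is nonzero and invariant under $W_N$, hence equal to $\so(N)$. So $\Gamma$ contains a matrix satisfying \eqref{good}. This proves Corollary \ref{groups}.

For Theorem \ref{main}, take for $\Gamma$ the group generated by the support of $\mu$. Choose $g_1,\dots,g_m$ in the support, and signs, such that $g_1^{\pm1}\cdots g_m^{\pm1}$ satisfies \eqref{good}. By \eqref{oneg} there are open neighborhoods $\mathcal U_i$ of $g_i$ and a constant $C$ such that
\[
\|f-Pf\|^2\le C\sum_{i=1}^m\sum_{\sigma\in W_N}D_f(\sigma h_i\sigma^{-1})^2\qquad\text{for all }h_i\in\mathcal U_i\ .
\]
Average each $h_i$ with respect to $\mu$ conditioned on $\mathcal U_i$. The symmetry of $\mu$ yields
\[
\|f-Pf\|^2\le C\,|W_N|\Big(\sum_{i=1}^m\frac1{\mu(\mathcal U_i)}\Big)\cE_\mu(f)\ .
\]
Any $\mu'$ weakly close to $\mu$ has $\mu'(\mathcal U_i)\ge\mu(\mathcal U_i)/2$. This gives the last assertion of the theorem. \qed

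\begin{remark}
Only a bounded part of $W_N$ is needed if $\Gamma$ is known to be dense. The matrices $J_a\oplus J_b$ generate a finite group whose order does not depend on $N$, and which contains $\rho$. Every dense subgroup of $O(N)$ that contains this group and one reflection has a spectral gap. In the argument above one takes for $s_u$ a suitable conjugate of the reflection, and one spans $\so(N)$ by finitely many $\Gamma$-conjugates of $E(y,y')$.
\end{remark}

\section{Connection between large and small angles}

In this section we prove Lemma \ref{core}. Let $K\subset O(2n)$ be the group of matrices that preserve or exchange the subspaces $\R^A$ and $\R^B$. Let $\cW=K\cap W_{2n}$. The operator $\Delta_\theta$ commutes with $\cW$. We measure almost invariance in the best available basis, by
\[
e_\theta(f)=\min_{h\in K}\langle hf,\Delta_\theta hf\rangle^{1/2}\ .
\]
This quantity is invariant under $K$. For positive integers $p$,
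\begin{equation}\label{basic}
e_{p\theta}(f)\le p\,e_\theta(f)\ ,\qquad e_\theta(f)\le e_\theta(f')+2\|f-f'\|\ .
\end{equation}

Fix three particles $1\in A$ and $2,3\in B$. For an element $w$ of the free group on two letters $x,y$, let $|w|$ be its length and put
\[
w(t)=w\big(r_{12}(t),r_{13}(t)\big)\in SO(3)\ .
\]
Define
\[
\overline D_{w,\theta}(f)^2=\frac1{|\cW|}\sum_{\sigma\in\cW}D_f\big(\sigma w(\theta)\sigma^{-1}\big)^2\ .
\]
The triangle inequality gives
\begin{equation}\label{trivial}
\overline D_{w,\theta}(f)^2\le|w|^2\langle f,\Delta_\theta f\rangle\ .
\end{equation}

Let $u\mapsto u'$ be the automorphism $x\mapsto x^{-1}$, $y\mapsto y^{-1}$. We call $w$ \emph{special} if $w=u(u')^{-1}$ for some word $u$. Since $u'(t)=s_1u(t)s_1$, we then have $w(t)=s_{u(t)e_1}s_1$. Therefore
\[
w(t)=e^{\phi_w(t)E(e_1,v)}
\]
for an angle $\phi_w(t)\in[0,\pi]$ and a unit vector $v$ in the span of $e_2,e_3$. The next lemma says that special words reproduce the model with a new angle.

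\begin{lemma}\label{renorm}
If $n$ is even and $w$ is special, then $e_{\phi_w(\theta)}(f)\le\overline D_{w,\theta}(f)$. In particular, $e_{\phi_w(\theta)}(f)\le|w|\,e_\theta(f)$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_w(\theta)$ and $v=\cos\chi\ e_2+\sin\chi\ e_3$. Divide $B$ into pairs $(j,j')$, and let $O\in K$ be the product of the rotations $r_{jj'}(\chi)$. Then
\[
Oe_j=\cos\chi\ e_j+\sin\chi\ e_{j'}\ ,\qquad Oe_{j'}=\cos\chi\ e_{j'}+\sin\chi\,(-e_j)\ .
\]
So each rotation $Or_{ab}(\phi)O^{-1}$, with $a\in A$ and $b\in B$, is conjugate to $w(\theta)$ under $\cW$. Hence $\overline D_{w,\theta}(f)^2$ is the average over $\sigma\in\cW$ of $\langle f,\sigma O\Delta_\phi O^{-1}\sigma^{-1}f\rangle$. Each of these numbers is at least $e_\phi(f)^2$. The second claim follows from \eqref{trivial}, applied to the minimizing $hf$.
\end{proof}

The main step is to replace the length of $w$ in \eqref{trivial} by the size of its derivative $\dot w$ with respect to the angle. Matrices carry the operator norm.

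\begin{lemma}\label{key}
Let $w$ belong to the commutator subgroup of $\langle x^4,y^4\rangle$, and let $\kappa>\max_t\|\dot w(t)\|^2$. If $n$ is large enough, then
\[
\overline D_{w,\theta}(f)^2\le\kappa\,\langle f,\Delta_\theta f\rangle+n^2\|\Delta_\theta f\|^2
\]
for all $\theta$ and in all unitary representations of $O(2n)$.
\end{lemma}

We postpone the proof to the appendix and choose the word.

\begin{lemma}\label{word}
There are a special word $w$ in the commutator subgroup of $\langle x^4,y^4\rangle$ and an integer $M\ge2$ such that
\[
\max_t\|\dot w(t)\|\le\frac1{32M}\ ,\qquad \phi_w(t)=t^Ma(t)\quad\text{for small }t\ge0\ ,
\]
where $a$ is real analytic and $a(0)>0$.
\end{lemma}

\begin{proof}
Thom \cite[Corollary 1.2]{Thom} proved that for every $\varepsilon>0$ there is a nontrivial word in two letters whose values on $U(3)\times U(3)$ all lie within $\varepsilon$ of the identity. So there is a nontrivial $u_0\in\langle x^4,y^4\rangle$ with $\|u_0(t)-I\|\le1/4$ for all $t$. Define
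\[
u_{j+1}=[u_j,\,z_ju_jz_j^{-1}]\ ,
\]
where $z_j\in\{x^4,y^4\}$ does not commute with $u_j$. Maximal cyclic subgroups of a free group are malnormal, so $u_{j+1}\ne1$. We have $|u_{j+1}|\le8|u_j|$. Since $\|[g,h]-I\|\le2\|g-I\|\|h-I\|$, we also have $2\|u_j(t)-I\|\le2^{-2^j}$. For large $j$, the word $w=u_j(u_j')^{-1}$ thus satisfies
\[
|w|^2\max_t\|w(t)-I\|\le2^{-6}\ .
\]

The reduced words $u_j$ and $u_j'$ differ in their first letter, so $w\ne1$. When $\cos t=1/3$, the rotations $r_{12}(t)$ and $r_{13}(t)$ generate a free group of rank two \cite{Swi}. Hence $w(t)-I$ is a nonzero trigonometric polynomial of degree at most $|w|$. It vanishes at $t=0$ to some order $M\le2|w|$. We have $M\ge2$ because $w$ is a product of commutators. The form of $\phi_w$ follows from
\[
8\sin^2\big(\phi_w(t)/2\big)=\operatorname{Tr}\big[(w(t)-I)^T(w(t)-I)\big]\ .
\]
By Bernstein's inequality, $\|\dot w\|\le|w|\max\|w-I\|\le2^{-6}/|w|\le1/(32M)$.
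\end{proof}

Fix this $w$ and write $\phi=\phi_w$. Let $\kappa=2^{-9}M^{-2}$, and fix an even $n$ for which Lemma \ref{key} holds. This is the $n$ of Lemma \ref{core}. Put $\tau=\kappa/n^2$.

For every $\theta$ and $f$ there is a vector $f'$ with
\begin{equation}\label{step}
\|f-f'\|\le\tau^{-1/2}e_\theta(f)\ ,\qquad e_{\phi(\theta)}(f')\le\frac1{16M}\,e_\theta(f)\ .
\end{equation}
Indeed, after replacing $f$ by $hf$ we may assume $e_\theta(f)^2=\langle f,\Delta_\theta f\rangle$. Let $f'$ be the projection of $f$ onto the spectral subspace $\{\Delta_\theta\le\tau\}$. The first bound is Chebyshev's inequality. Moreover $n^2\|\Delta_\theta f'\|^2\le\kappa\, e_\theta(f)^2$. Lemmas \ref{renorm} and \ref{key} then give $e_{\phi(\theta)}(f')^2\le2\kappa\,e_\theta(f)^2$, which is the second bound.

The iterates of $\phi$ skip most scales. The gain in \eqref{step} allows us to multiply the angle by an integer at each step, and this is enough to reach all of them.

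\begin{lemma}\label{scales}
There are absolute constants $t_*\in(0,1)$ and $C_*$ with the following property. For all $\theta,t\in(0,t_*]$ there is $\theta'\in[t/2,t]$ such that, for all $f$,
\[
e_{\theta'}(f)\le C_*\,\theta^{-1}e_\theta(f)\ .
\]
\end{lemma}

\begin{proof}
Choose $s_*\le1$ so small that
\[
0<s\phi'(s)\le2M\phi(s)\ ,\qquad \phi(s)\le\frac s{8M}\qquad\text{for }0<s\le s_*\ .
\]
Let $t_*=\phi(s_*)$. Put $t_0=t$ and, as long as $t_i\le t_*$, put $t_{i+1}=\phi^{-1}(t_i)/(4M)$. Then $2t_i\le t_{i+1}\le1$, so the sequence stops at some $t_m\in(t_*,1]$.

We construct angles $\theta_i\in[t_i/2,t_i]$ and vectors $f_i$ by descending induction. Start with $\theta_m=\lfloor t_m/\theta\rfloor\theta$ and $f_m=f$. By \eqref{basic},
\[
e_{\theta_m}(f)\le\theta^{-1}e_\theta(f)\ .
\]
Given $\theta_{i+1}$, let $s=\phi^{-1}(t_i)=4Mt_{i+1}$ and $p=\lfloor s/\theta_{i+1}\rfloor$. Then $p\le8M$ and $(1-\frac1{4M})s\le p\theta_{i+1}\le s$. Set $\theta_i=\phi(p\theta_{i+1})$. The bound on $\phi'$ gives
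\[
t_i\ \ge\ \theta_i\ \ge\ \Big(1-\frac1{4M}\Big)^{2M}t_i\ \ge\ \frac{t_i}2\ .
\]
Apply \eqref{step} to $f_{i+1}$ with the angle $p\theta_{i+1}$. We obtain $f_i$ with
\[
e_{\theta_i}(f_i)\le\tfrac12\,e_{\theta_{i+1}}(f_{i+1})\ ,\qquad
\|f_i-f_{i+1}\|\le8M\tau^{-1/2}e_{\theta_{i+1}}(f_{i+1})\ .
\]
Summing the geometric series gives $\|f_0-f\|\le16M\tau^{-1/2}e_{\theta_m}(f)$. By \eqref{basic}, the lemma holds with $\theta'=\theta_0$ and $C_*=1+32M\tau^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{core}]
It suffices to show $\|f\|\le C(\theta)e_\theta(f)$ in every irreducible representation $\pi$ that is nontrivial on $SO(2n)$, with $C(\theta)$ locally bounded and independent of $\pi$.

Let $L_{ij}=-\mathrm i\,\de\pi(E_{ij})$ be the angular momenta. They all have the same norm $\ell$, which is a positive integer. By the spectral theorem,
\begin{equation}\label{linear}
D_f(r_{ij}(t))\ge\tfrac12|t|\,\|L_{ij}f\|\qquad\text{if }|t|\ell\le1\ .
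\end{equation}
Let $\Lambda_1$ be the sum of $L_{ij}^2$ over $i\in A$, $j\in B$. Let $\Lambda_2$ be the sum over the unordered pairs inside $A$ and inside $B$. Both operators commute with $K$. Their sum is the Casimir operator, a scalar that is at least $\ell^2$. Hence
\begin{equation}\label{casimir}
\ell\|f\|\le\langle f,\Lambda_1f\rangle^{1/2}+\langle f,\Lambda_2f\rangle^{1/2}\ .
\end{equation}

Assume first that $0<\theta\le t_*$. Put $\varepsilon=C_*\theta^{-1}e_\theta(f)$ and let $\eta\in(0,t_*]$. Lemma \ref{scales} with $t=\eta/\ell$, together with \eqref{linear}, gives
\[
\langle f,\Lambda_1f\rangle^{1/2}\le4n\ell\varepsilon/\eta\ .
\]
Next use Lemma \ref{scales} with $t=\eta/\sqrt\ell$. We get $\theta'\in[t/2,t]$ and $h\in K$ such that each collision $r_{ab}(\theta')$ between $A$ and $B$ moves $hf$ by at most $n\varepsilon$. Let $i,k$ lie on one side and $j$ on the other. Then
\[
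[r_{ji}(\theta'),r_{jk}(\theta')]=r_{ik}(\pm\theta'^2)\,e^Y\ ,\qquad Y\in\so(3)\ ,\quad\|Y\|\le C_0\theta'^3\ ,
\]
with an absolute constant $C_0$. Since $Y$ is conjugate to $\|Y\|E_{12}$, we have $\|\de\pi(Y)\|=\ell\|Y\|$. By \eqref{linear},
\[
\tfrac12\theta'^2\|L_{ik}hf\|\le4n\varepsilon+C_0\ell\theta'^3\|f\|\ .
\]
There are fewer than $n^2$ such pairs, so
\[
\langle f,\Lambda_2f\rangle^{1/2}\le n\ell\big(32n\varepsilon/\eta^2+2C_0\eta\|f\|\big)\ .
\]
Take $\eta=\min\{t_*,1/(4C_0n)\}$. Then \eqref{casimir} gives $\|f\|\le C\theta^{-1}e_\theta(f)$ with an absolute constant $C$.

Finally, let $\theta\notin\frac\pi2\Z$ be arbitrary. The rotations $r_{12}(\theta)$ and $r_{13}(\theta)$ have perpendicular axes and the same order, which is not $1$, $2$ or $4$. By the classification of the closed subgroups of $SO(3)$, they generate a dense subgroup. So there is a special word $\tilde w$ with $0<\phi_{\tilde w}(\theta)<t_*$, and this remains true for nearby angles. Lemma \ref{renorm} reduces the claim to the case already treated.
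\end{proof}

\section{Proof of Theorem \ref{uniform}}

We compare with the models in which a collision completely randomizes the pair. In case (a), let $P_{ij}$ average over all rotations of $(v_i,v_j)$. In case (b), let $P_{ij}$ average over all rotations of $v_i-v_j$, with $v_i+v_j$ fixed. It is known that
\begin{equation}\label{known}
N\binom N2^{-1}\sum_{i<j}\|F-P_{ij}F\|_2^2\ge\frac12\Big\|F-\int F\Big\|_2^2\ .
\end{equation}
The sharp constant is $\frac{N+2}{2(N-1)}$ in case (a), by \cite{CCL,Mas}. It is $\frac{2N}{3(N-1)}$ for $N\ge3$ in case (b), by \cite{CGL}.

Suppose that for one number $N_1$ we have
\begin{equation}\label{local}
\cE_{\mu_{N_1}}(f)\ge c_1\|f-Pf\|^2
\end{equation}
in every unitary representation of $O(V)$. Here $V=\R^{N_1}$ in case (a), and $V=\{\vau\in(\R^3)^{N_1}:\sum v_i=0\}$ in case (b). For $N\ge N_1$, let $O(V)$ act on a chosen set of $N_1$ particles. For $i,j$ in this set, $P_{ij}$ averages over a subgroup of $SO(V)$, so $\|F-P_{ij}F\|\le\|F-PF\|$. Average \eqref{local} over all such sets and pairs. Then \eqref{known} gives the theorem with $c=c_1/2$.

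In case (a), \eqref{local} is Theorem \ref{main}, with $N_1$ a large multiple of $q$.

In case (b) we take $N_1=2n$. By the assumption on $\beta$, its support contains a basis $\omega_1,\omega_2,\omega_3$ of $\R^3$ that cannot be split into two mutually orthogonal parts. The collision $T^\omega_{ij}$ is the reflection with normal $(e_i-e_j)\otimes\omega$. Let $\Gamma\subset O(V)$ be generated by the $T^{\omega_a}_{ij}$. It contains $T^\omega_{ij}$ for every $\omega$ in the orbit $\Phi$ of the three vectors under the group generated by $s_{\omega_1},s_{\omega_2},s_{\omega_3}$.

Two vectors $\omega,\omega'\in\Phi$ make an angle $\alpha\notin\frac\pi4\Z$. Otherwise $\Phi$ would be finite, and hence an irreducible root system of type $A_3$, $B_3$ or $H_3$. Each of these contains the angle $\pi/3$. Write $\omega'=\cos\alpha\ \omega+\sin\alpha\ \omega''$ with a unit vector $\omega''\perp\omega$. For $1\le p\le n$ define the orthonormal vectors
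\[
y_p=\frac{e_{2p-1}-e_{2p}}{\sqrt2}\otimes\omega\ ,\qquad
y_p'=\frac{e_{2p-1}-e_{2p}}{\sqrt2}\otimes\omega''\ .
\]
Then
\[
T^{\omega'}_{2p-1,2p}T^\omega_{2p-1,2p}=e^{2\alpha E(y_p,y_p')}\ .
\]
For $m\ne p$, the element $T^\omega_{2p-1,2m-1}T^\omega_{2p,2m}$ exchanges $y_p$ and $y_m$ and fixes $y_p'$. So $\Gamma$ contains all the rotations $e^{2\alpha E(y_m,y_p')}$. By Lemma \ref{core},
\[
\sup_tD_f\big(e^{tE(y_1,y_1')}\big)\le C\max_{a,i,j}D_f(T^{\omega_a}_{ij})\ .
\]

The group $\Gamma$ is infinite, since $2\alpha\notin\frac\pi2\Z$. It acts irreducibly on $V$, since the normals of its generators span $V$ and cannot be split into two mutually orthogonal parts. An infinite irreducible group generated by reflections is dense in $O(V)$ \cite{EP}. Hence finitely many $\Gamma$-conjugates of $E(y_1,y_1')$ span $\so(V)$, and Lemma \ref{span} yields
\[
\|f-Pf\|^2\le C\sum_{a=1}^3\sum_{i<j}D_f(T^{\omega_a}_{ij})^2\ .
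\]
Only finitely many words in the generators were used. The conditions on $\alpha$ and on spanning are open. So the same words, and one constant $C$, work for all triples near $(\omega_1,\omega_2,\omega_3)$. Integrating over these triples with respect to $\beta^{\otimes3}$ gives \eqref{local}. \qed

\appendix
\section{Proof of Lemma \ref{key}}

We argue by contradiction and pass to infinitely many particles. In the limit, the displacement caused by a collision is a collision invariant. We then show that the part of it seen by $w$ transforms like an angular momentum.

\subsection{The limit}
Suppose the inequality fails for infinitely many $n$, with angles $\theta_n$ and vectors $f_n$. By \eqref{trivial} we may normalize so that
\begin{equation}\label{contra}
\langle f_n,\Delta_{\theta_n}f_n\rangle=1\ ,\qquad
\overline D_{w,\theta_n}(f_n)^2>\kappa\ ,\qquad
n^2\|\Delta_{\theta_n}f_n\|^2\le|w|^2\ .
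\end{equation}

We first symmetrize. Replace the Hilbert space by the space of functions $\Psi$ on $\cW$ with values in it, with normalized counting measure. Let $g\in O(2n)$ act by $(g\Psi)(\sigma)=\sigma g\sigma^{-1}\Psi(\sigma)$, and replace $f_n$ by the constant function. The unitary operators $(U_\rho\Psi)(\sigma)=\Psi(\sigma\rho)$, $\rho\in\cW$, fix $f_n$. Conjugation by $U_\rho$ sends the operator of $g$ to the operator of $\rho g\rho^{-1}$. From now on permutations and sign changes act through the $U_\rho$.

An \emph{edge} $ij$ is an ordered pair of particles on opposite sides. We write $r_{ij}=r_{ij}(\theta_n)$, so that $r_{ji}=r_{ij}^{-1}$. After the symmetrization, $\|r_{ij}f_n-f_n\|=1$ for every edge and $\|w(\theta_n)f_n-f_n\|^2>\kappa$. The last bound in \eqref{contra} is unchanged.

Regard $A$ and $B$ as initial segments of two fixed infinite sets. Let $\mathcal H$ be an ultraproduct of the Hilbert spaces. The collisions $r_{ij}$, the sign changes $s_i$, the finite permutations of each side, and the exchange of the two sides all act on $\mathcal H$. For a word $g$ in the $r_{ij}$, the sequence $gf_n-f_n$ is bounded and defines a vector $b(g)\in\mathcal H$. For words $g,h$ and any of these symmetries $\sigma$,
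\[
b(gh)=b(g)+g\,b(h)\ ,\qquad \sigma b(g)=b(\sigma g\sigma^{-1})\ .
\]
Moreover $\|b(r_{ij})\|=1$ and $\|b(w)\|^2\ge\kappa$, where $w$ stands for $w(r_{12},r_{13})$. We will show that $\|b(w)\|\le\max_t\|\dot w(t)\|$, which is a contradiction.

For $k\in\Z$ write
\[
b(r_{ij}^k)=u^{(k)}_{ij}+\tfrac12d^{(k)}_{ij}\ ,\qquad d^{(k)}_{ij}=b(r_{ij}^k)+b(r_{ij}^{-k})\ .
\]
We say that a vector has \emph{parity} $I$ if $s_i$ multiplies it by $-1$ for $i\in I$ and fixes it for $i\notin I$. Vectors of different parities are orthogonal. The vector $u^{(k)}_{ij}=-u^{(k)}_{ji}$ has parity $\{i,j\}$, and $d^{(k)}_{ij}=d^{(k)}_{ji}$ has empty parity. We also put
\[
C_{ij}=\tfrac12(r_{ij}+r_{ij}^{-1})\ ,\qquad S_{ij}=\tfrac12(r_{ij}-r_{ij}^{-1})\ ,
\]
so that $S_{ij}^2=C_{ij}^2-1$. The operator $C_{ij}$ preserves parities, and $S_{ij}$ changes them at $i$ and $j$.

\subsection{Locality and collision invariance}
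If $g$ and $h$ commute, then
\begin{equation}\label{commute}
\|(g-1)(h-1)f_n\|^2=\big\langle(2-g-g^{-1})f_n,\,(2-h-h^{-1})f_n\big\rangle\ .
\end{equation}
Consider the inner product on the right for two collisions. By symmetry it takes one of three real values $a_0,a_1,a_2$, according to whether the collisions share $0$, $1$ or $2$ particles. We have $|a_1|\le a_2\le4$, and $a_0\ge0$ by \eqref{commute}. The last bound in \eqref{contra} reads
\[
a_2+2(n-1)a_1+(n-1)^2a_0\le|w|^2\ .
\]
Hence $a_0\to0$ and $\limsup a_1\le0$. By \eqref{commute}, the first fact gives \emph{locality}: $b(r_{ij}^k)$ is fixed by every collision that involves neither $i$ nor $j$.

From now on $1,2,3,4$ denote any four distinct particles with $1,4$ on one side and $2,3$ on the other. Put
\[
G=r_{12}r_{34}\ ,\qquad H=r_{13}r_{24}\ .
\]
These commute, because on $\R^4=\R^2\otimes\R^2$ they are $I\otimes r$ and $r\otimes I$ for a plane rotation $r$. By locality, $b(G^k)=b(r_{12}^k)+b(r_{34}^k)$, and likewise for $H$. So \eqref{commute} and symmetry give
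\begin{equation}\label{square}
\|(H^k-1)b(G^k)\|^2=\big\langle d^{(k)}_{13}+d^{(k)}_{24},\,d^{(k)}_{12}+d^{(k)}_{34}\big\rangle=4\big\langle d^{(k)}_{13},d^{(k)}_{12}\big\rangle\ .
\end{equation}
For $k=1$ the right side is $4\lim a_1\le0$. Thus $H$ fixes $b(G)$. Since $H$ commutes with $G$, it fixes $b(G^k)$ for every $k$. Therefore
\begin{equation}\label{invariant}
H\ \text{ fixes }\ u^{(k)}_{12}+u^{(k)}_{34}\ \text{ and }\ d^{(k)}_{12}+d^{(k)}_{34}\ .
\end{equation}
Returning to \eqref{square}, we see that the vectors $d^{(k)}$ of two edges with exactly one common particle are orthogonal.

\subsection{The even part}
Write $d=d^{(k)}$ and $Z=d_{12}+d_{34}$. By \eqref{invariant}, $r_{24}Z=r_{13}^{-1}Z$. Applying $s_2$ gives $r_{24}^{-1}Z=r_{13}^{-1}Z$. Hence $S_{24}Z=0$, that is,
\[
S_{24}d_{12}=-S_{24}d_{34}\ .
\]
The right side does not depend on the particle $1$. The vectors $d_{12}$ for different choices of this particle are orthogonal and have equal norms, so their averages tend to zero. Both sides therefore vanish. Since $d_{12}=d_{21}$, relabeling gives
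\begin{equation}\label{even}
r_{13}^2\,d^{(k)}_{12}=d^{(k)}_{12}\ .
\end{equation}

\subsection{The odd part}
Let $\cK$ be the space of families $z=(z_{ij})$ of vectors in $\mathcal H$, indexed by the edges, with the following properties:
\begin{itemize}
\item[(i)] $z_{ij}=-z_{ji}$ has parity $\{i,j\}$, and $\sigma z_{ij}=z_{\sigma(i)\sigma(j)}$ for the permutations $\sigma$ above, including the exchange of the sides;
\item[(ii)] $z_{ij}$ is fixed by every collision that involves neither $i$ nor $j$;
\item[(iii)] $H$ fixes $z_{12}+z_{34}$, for every choice of $1,2,3,4$.
\end{itemize}
This is a Hilbert space with norm $\|z\|=\|z_{12}\|$. It contains every $u^{(k)}$.

Write (iii) as $r_{24}(z_{12}+z_{34})=r_{13}^{-1}(z_{12}+z_{34})$. The components of parities $\{1,2\}$ and $\{1,4\}$ are
\begin{equation}\label{parts}
C_{24}z_{12}=C_{13}z_{12}\ ,\qquad S_{24}z_{12}=-S_{13}z_{34}\ .
\end{equation}
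Define
\[
(\oc z)_{12}=C_{13}z_{12}\ ,\qquad(\ov z)_{12}=C_{12}z_{12}\ ,\qquad[z]_{14}=S_{24}z_{12}\ .
\]
By \eqref{parts}, $(\oc z)_{12}$ does not depend on the particle $3$. Likewise $[z]_{14}$ does not depend on the particle $2$, and $[z]_{14}=-[z]_{41}$.

We check that $\oc z$ and $\ov z$ belong to $\cK$. Properties (i) and (ii) are immediate; for $\oc z$ one chooses the particle $3$ away from the given collision. For (iii), let $Z=z_{12}+z_{34}$. The vector
\[
\tfrac12(G+G^{-1})Z=(\ov z)_{12}+(\ov z)_{34}
\]
is fixed by $H$, because $G$ commutes with $H$. Next choose new particles $5$ on the side of $2$ and $6$ on the side of $1$. Then $G'=r_{15}r_{36}$ commutes with $r_{13}r_{56}$ and with $r_{24}$, hence with $Hr_{56}$. Since $Hr_{56}$ fixes $Z$, it fixes
\[
\tfrac12(G'+G'^{-1})Z=(\oc z)_{12}+(\oc z)_{34}\ .
\]
By (ii) this vector is fixed by $r_{56}$, and so it is fixed by $H$.

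Thus $\oc$ and $\ov$ are self-adjoint contractions on $\cK$. Let $\os=(1-\oc^2)^{1/2}$. For $i\ne k$ on one side and $j$ on the other, the definitions and $S_{jk}^2=C_{jk}^2-1$ give
\begin{equation}\label{rules}
\begin{aligned}
C_{jk}z_{ij}&=(\oc z)_{ij}\ ,&\qquad S_{jk}z_{ij}&=[z]_{ik}\ ,\\
C_{jk}[z]_{ik}&=[\oc z]_{ik}\ ,&\qquad S_{jk}[z]_{ik}&=-(\os^2z)_{ij}\ .
\end{aligned}
\end{equation}
They also give $\|[z]_{ik}\|=\|\os z\|$.

It remains to find how $r_{12}$ acts on $z_{12}$. We claim that
\begin{equation}\label{onsite}
\os\,\oc\,(\ov-1)=0\ .
\end{equation}
The operator $\frac12(G+G^{-1})=C_{12}C_{34}+S_{12}S_{34}$ commutes with $H$ and sends $z_{12}$ to $(\ov z)_{12}$. Hence
\[
H(\ov z)_{12}=(C_{12}C_{34}+S_{12}S_{34})\,Hz_{12}\ .
\]
The vector $Hz_{12}$ has four components, of parities $\{1,2\}$, $\{3,4\}$, $\{1,4\}$ and $\{2,3\}$. The last two are $[\oc z]_{14}$ and $-[\oc z]_{23}$. We take the component of parity $\{1,4\}$ in the displayed identity and use \eqref{rules}:
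\[
[\oc\ov z]_{14}=C_{12}C_{34}[\oc z]_{14}-S_{12}S_{34}[\oc z]_{23}
=[\oc^3z]_{14}+[\os^2\oc z]_{14}=[\oc z]_{14}\ .
\]
Here we used $S_{34}[z']_{23}=(\os^2z')_{24}$ and $S_{12}z'_{24}=-[z']_{14}$, valid for all $z'\in\cK$. Taking the norm of the difference proves \eqref{onsite}.

Let $\cK_1$ be the orthogonal complement of $\ker(\os\oc)$, and let $\Pi$ be the projection onto it. By \eqref{onsite} and its adjoint, $\Pi\ov=\Pi=\ov\Pi$. For $z\in\cK_1$ we thus have $C_{12}z_{12}=z_{12}$, that is,
\begin{equation}\label{fixed}
r_{12}z_{12}=z_{12}\ .
\end{equation}
For $z\in\ker(\os\oc)$ we have $(r_{13}^2-r_{13}^{-2})z_{12}=4S_{13}C_{13}z_{12}=0$, that is,
\begin{equation}\label{degenerate}
r_{13}^4z_{12}=z_{12}\ .
\end{equation}

\subsection{Conclusion}
The cocycle identity gives
\[
b(r_{12}^{k+1})+b(r_{12}^{k-1})=d^{(1)}_{12}+2C_{12}b(r_{12}^k)\ .
\]
Its odd part is $u^{(k+1)}+u^{(k-1)}=2\ov u^{(k)}$. Since $\Pi\ov=\Pi$ and $u^{(0)}=0$, we get $\Pi u^{(k)}=k\zeta$, where $\zeta=\Pi u^{(1)}$ and $\|\zeta\|\le1$.

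Restrict $b$ to the free group on $x=r_{12}$ and $y=r_{13}$. Let $b_1$ be the cocycle with $b_1(x)=\zeta_{12}$ and $b_1(y)=\zeta_{13}$, and let $b_0=b-b_1$. By \eqref{fixed}, $b_1(x^k)=k\zeta_{12}$, and so
\[
b_0(x^k)=\tfrac12d^{(k)}_{12}+\big((1-\Pi)u^{(k)}\big)_{12}\ .
\]
By \eqref{even} and \eqref{degenerate}, this vector is fixed by $y^4$. In the same way $b_0(y^k)$ is fixed by $x^4$. By induction on the length, every $g\in\langle x^4,y^4\rangle$ satisfies $b_0(g)=b_0(x^m)+b_0(y^{m'})$, where $m$ and $m'$ are the exponent sums of $x$ and $y$ in $g$. In particular, $b_0(w)=0$.

To compute $b_1$, give $\so(3)$ the inner product in which $E_{12},E_{13},E_{23}$ are orthonormal. The associated norm is the operator norm. Define $T:\so(3)\otimes\cK_1\to\mathcal H$ by
\[
T(E_{12}\otimes z)=z_{12}\ ,\qquad T(E_{13}\otimes z)=z_{13}\ ,\qquad T(E_{23}\otimes\os z)=[z]_{23}\ .
\]
The operator $\os$ is injective with dense range on $\cK_1$, and the three images have different parities. So $T$ extends to an isometry.

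Diagonalize $\oc$ on $\cK_1$, writing $\oc=\cos t$ and $\os=\sin t$ with $t\in[0,\pi]$. Conjugation by $r_{jk}(t)$ fixes $E_{jk}$ and acts by
\[
E_{ij}\mapsto\cos t\,E_{ij}+\sin t\,E_{ik}\ ,\qquad E_{ik}\mapsto\cos t\,E_{ik}-\sin t\,E_{ij}\ .
\]
Comparing with \eqref{rules} and \eqref{fixed}, we see that $T$ intertwines conjugation by $r_{12}(t)$ and $r_{13}(t)$ with $x$ and $y$.

For the conjugation action, the cocycle with values $E_{12}$ at $x$ and $E_{13}$ at $y$ is $g\mapsto\dot g(t)g(t)^{-1}$. Let $m_\zeta$ be the spectral measure of $\zeta$. Its mass is at most one, and therefore
\[
\|b(w)\|^2=\|b_1(w)\|^2=\int\|\dot w(t)w(t)^{-1}\|^2\,m_\zeta(\de t)\le\max_t\|\dot w(t)\|^2<\kappa\ .
\]
This contradicts $\|b(w)\|^2\ge\kappa$ and proves Lemma \ref{key}. \qed

\end{document}
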